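\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}\newtheorem{remark}{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Br}{\mathfrak{B}}
\newcommand{\del}{\partial}
\newcommand{\ddb}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\vphi}{\varphi}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PU}{PU}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ch}{ch}
\begin{document}
\title[Hyperbolic 2-spheres and negatively curved K\"ahler manifolds]
{Hyperbolic $2$-spheres with colliding conical singularities\\
and compact K\"ahler manifolds of negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

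\begin{abstract}
We construct compact K\"ahler orbifolds of negative sectional curvature from
the metrics on $\M_{0,n}$ whose potential is the Liouville action of a
hyperbolic $2$-sphere with conical singularities. The orders of the
singularities satisfy the integrality conditions of Deligne and Mostow, but
their sum exceeds $2$. We obtain a smooth compact K\"ahler fourfold of negative
curvature, no finite cover of which is homotopy equivalent to a ball quotient,
or to a cover of a ball quotient branched along a smooth totally geodesic
divisor. We also obtain negatively curved orbifolds of dimensions $3$ and $4$
whose universal covers have no equivariant branched map to the ball.
\end{abstract}

\maketitle

\section{Introduction}
The classical compact K\"ahler manifolds of negative sectional curvature are the
quotients of the unit ball $\BB^d\subset\CC^d$. One way of producing them goes
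back to Schwarz and Picard. Consider flat metrics on the Riemann sphere
$\widehat\CC$ with conical singularities of orders
$\alpha_1,\dots,\alpha_n\in(0,1)$, that is, of angles $2\pi(1-\alpha_i)$. The
Gauss--Bonnet formula forces
\begin{equation*}
\alpha_1+\dots+\alpha_n=2,
\end{equation*}
and the moduli space $\M_{0,n}$ of such metrics is locally modelled on
$\BB^{n-3}$. Deligne and Mostow \cite{DM,Mos} and Thurston \cite{Thu} proved that
its completion is a ball quotient when those of the numbers
$(1-\alpha_i-\alpha_j)^{-1}$ that are positive are integers, half-integers being
allowed if $\alpha_i=\alpha_j$.

Negatively curved compact K\"ahler manifolds not covered by the ball are scarce.
Mostow and Siu \cite{MS} found the first surfaces in 1980, Zheng \cite{Zh1,Zh2}
found more, and Deraux \cite{Der} found a threefold. Examples in every dimension
came from the work of Stover and Toledo \cite{StT}. They are covers of ball
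quotients branched along smooth totally geodesic divisors, with the metrics of
\cite{Zh1} (see also \cite{GH}). In all these constructions one starts from a
complex hyperbolic metric that is singular along a divisor, and repairs it. In
dimensions $d\geq3$, every example known to us comes with an equivariant
holomorphic map with discrete fibers from its universal cover to $\BB^d$.

Now let
\begin{equation*}
\alpha_1+\dots+\alpha_n>2.
\end{equation*}
Then the sphere carries a hyperbolic metric with the given singularities.
Takhtajan and Zograf \cite{TZ} associated with it a metric on $\M_{0,n}$ of
Weil--Petersson type. They proved that this metric is K\"ahler, and that the
critical value of the Liouville action is, up to sign, its potential.

Our aim is to show that the integrality conditions remain effective in this
range, where the local model $\BB^{n-3}$ is absent. To every \emph{admissible}
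set of orders $\alpha$ (see Section 2) we attach a compact complex orbifold
$X_\alpha$ of dimension $d=n-3$, and we prove the following.
\begin{itemize}
\item[(I)] $X_\alpha$ carries a smooth K\"ahler metric of negative sectional
curvature.
\item[(II)] For
$\alpha=(\frac16,\frac16,\frac16,\frac16,\frac16,\frac{19}{30},\frac{19}{30})$
the orbifold $X_\alpha$ is finitely covered by a compact fourfold $M$ with
\begin{equation*}
\int_M(5c_2-2c_1^2)^2>0.
\end{equation*}
This number is zero for ball quotients and negative for the branched covers
above, so $M$ is not commensurable with any of them, even up to homotopy.
\item[(III)] For this $\alpha$, for $\alpha=(\frac3{10},\dots,\frac3{10})$ with
$n=7$, and for infinitely many $\alpha$ with $n=6$, the universal cover of
$X_\alpha$ has no holomorphic map to $\BB^d$ with discrete fibers that is
equivariant under $\pi_1^{\mathrm{orb}}(X_\alpha)$.
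\end{itemize}
The construction has limits. We know no admissible set with $n\geq8$. We do not
know whether the other orbifolds in (III) are finitely covered by manifolds, or
whether (III) persists for subgroups of finite index.

Section 2 describes the orbifolds and gives uniform estimates for the Liouville
equation. In Section 3 we bound the curvature of the metric of \cite{TZ} on both
sides, starting from the formula of Tromba \cite{Tro} and Wolpert \cite{Wol} in
the conical version of Schumacher and Trapani \cite{ST}. In Section 4 these
bounds and the complex Monge--Amp\`ere equation give enough regularity at the
collisions to smooth the metric, which proves (I) --- Theorem \ref{T1}. No
asymptotic expansion at multiple collisions is needed. Section 5 proves
(II) --- Theorems \ref{T2} and \ref{T3}, and Section 6 proves
(III) --- Theorem \ref{T4}.

\section{Background material}
Let $n\geq5$, $d=n-3$ and $0<\alpha_i<1$. We write
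$\alpha(I)=\sum_{i\in I}\alpha_i$ and assume that
\begin{equation*}
\delta=\alpha_1+\dots+\alpha_n-2>0.
\end{equation*}
For distinct $z_1,\dots,z_n\in\CC$, let $e^\vphi|dz|^2$ be the unique metric of
curvature $-1$ on $\widehat\CC$ with a conical singularity of order $\alpha_i$ at
each $z_i$. Its area form is $dA=e^\vphi d^2z$. The cotangent space to $\M_{0,n}$
consists of the quadratic differentials
\begin{equation}\label{Q}
Q(z)=\frac{P(z)}{(z-z_1)\cdots(z-z_n)},\qquad \deg P\leq n-4,
\end{equation}
where $Q$ stands for the covector $-\pi\sum_i(\res_{z_i}Q)\,dz_i$. Put
\begin{equation}\label{norm}
\|Q\|^2=\iint_\CC|Q|^2e^{-\vphi}\,d^2z.
\end{equation}
The dual metric $g$ on $\M_{0,n}$ is K\"ahler \cite[Corollary 1]{TZ}, and it is
invariant under permutations preserving $\alpha$. Every tangent vector is
represented by a unique Beltrami differential $\mu=\overline Qe^{-\vphi}$, and
its squared length is $\iint|\mu|^2dA$.

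Suppose that the indices $1,\dots,n$ are colored, so that indices of the same
color have the same order. Let $\Sigma$ be the group of permutations preserving
the colors. We call $\alpha$ \emph{admissible} if the following conditions hold.
\begin{itemize}
\item[(a)] For every $I\subset\{1,\dots,n\}$, either $\alpha(I)<1$ or
$\alpha(I^c)<1$.
\item[(b)] If $i\ne j$ and $\theta_{ij}=1-\alpha_i-\alpha_j$ is positive, then
there is an integer $m_{ij}$ such that $\theta_{ij}=2/m_{ij}$ when $i$ and $j$
have the same color, and $\theta_{ij}=1/m_{ij}$ otherwise.
\end{itemize}
Our examples, with colors separated by semicolons, are
\begin{align*}
\alpha^A&=\left(\tfrac16,\tfrac16,\tfrac16,\tfrac16,\tfrac16;\,
\tfrac{19}{30};\,\tfrac{19}{30}\right),&&m_{12}=3,\quad m_{16}=m_{17}=5,\\
\alpha^B&=\left(\tfrac3{10},\dots,\tfrac3{10}\right),\quad n=7,&&m_{12}=5,\\
\alpha^{(p)}&=\left(\tfrac12-\tfrac1p,\dots,\tfrac12-\tfrac1p;\,\tfrac1p\right),
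\quad n=6,\ p\geq9,&&m_{12}=p,\quad m_{16}=2.
\end{align*}
Here $\delta$ equals $\frac1{10}$, $\frac1{10}$ and $\frac12-\frac4p$
respectively. To check (a) for $\alpha^A$, note that one of $I,I^c$ either
contains neither $6$ nor $7$, or contains one of them and at most two other
indices. For $\alpha^B$ one of the two sets has at most three elements, and for
$\alpha^{(p)}$ one of them contains at most two of the indices $1,\dots,5$.

Let $\alpha$ be admissible. Denote by $U\subset\widehat\CC^{\,n}$ the set of
configurations in which every cluster $I$ of coinciding points has
$\alpha(I)<1$. By (a) and $\delta>0$, this inequality is equivalent to
$\alpha(I)<\alpha(I^c)$, and $\alpha(I)=\alpha(I^c)$ never occurs. Therefore
\begin{equation*}
Y_\alpha=U/\PGL(2,\CC)
\end{equation*}
is a geometric invariant theory quotient without strictly semistable points. It
is a compact complex manifold containing $\M_{0,n}$ \cite[\S4]{DM}. Near a
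configuration with clusters $I_1,\dots,I_r$ it is the product of a polydisc and
neighborhoods of $0$ in the spaces $V_{I_k}$, where $V_I$ is $\CC^I$ modulo
translations. Let $\Sigma_I\subset\Sigma$ be the subgroup moving only elements
of $I$. The following is the elliptic case of the Deligne--Mostow theory; see
\cite[\S5]{CHL}, and also \cite{Mos,Thu}.

\begin{lemma}\label{local}
Let $\alpha(I)<1$, and suppose that {\rm(b)} holds for $i,j\in I$. Then there are
a finite complex reflection group $R_I$ acting on $\CC^{|I|-1}$ and an isomorphism
\begin{equation*}
\CC^{|I|-1}/R_I\cong V_I/\Sigma_I.
\end{equation*}
The map $\CC^{|I|-1}\to V_I/\Sigma_I$ is branched exactly over the loci
$z_i=z_j$, with orders $m_{ij}$. The coordinates on $\CC^{|I|-1}$, viewed as
multi-valued functions on $V_I$, are homogeneous of degree $1-\alpha(I)$.
\end{lemma}

The lemma involves only the orders inside one cluster, so it does not depend on
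$\delta$.\footnote{In our examples $R_I$ is cyclic or is one of the Shephard
groups $G_4$, $G_{25}$, $G_{32}$, $G_{18}$, $G_{16}$, $G(p,1,2)$. For these
groups see also \cite{Cox,OS}.} The products of these branched covers are simply
connected, so the remaining finite symmetries of a configuration lift to them.
They are the charts of a compact complex orbifold $X_\alpha$ with underlying
space $Y_\alpha/\Sigma$. By van Kampen's theorem, its fundamental group
$\Gamma_\alpha$ is a quotient of the color-preserving mapping class group of the
$n$-pointed sphere. One divides by the $m_{ij}$-th powers of the half twists
(for equal colors) or Dehn twists (for different colors) about all pairs $i,j$
with $\theta_{ij}>0$.

We now turn to the Liouville equation. Let $d\Omega$, $\Delta$ and $[z,w]$ be the
area form, the Laplacian and the chordal distance of the unit sphere. Write
\begin{equation*}
dA=W\,d\Omega,\qquad W=e^u\,\Pi,\qquad \Pi(z)=\prod_{i=1}^n[z,z_i]^{-2\alpha_i}.
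\end{equation*}
Then $u$ is continuous, and the Liouville equation becomes
\begin{equation}\label{Leq}
\Delta u=2e^u\,\Pi-\delta.
\end{equation}
Let $G(z,w)$ be the kernel, with respect to $dA$, of the operator
$2(2-W^{-1}\Delta)^{-1}$. Thus, when $Wf\in L^r(d\Omega)$ for some $r>1$, the
function $h=\iint G(\cdot,w)f(w)\,dA(w)$ is the continuous solution of
\begin{equation}\label{Green}
-\Delta h+2Wh=2Wf.
\end{equation}
The kernel $G$ is symmetric and positive definite.

\begin{lemma}\label{est}
Let $\mathcal K\subset U\cap\CC^n$ be compact. There is a constant $C$ such that,
for every configuration of distinct points in $\mathcal K$,
\begin{itemize}
\item[(i)] $|u|\leq C$;
\item[(ii)] $C^{-1}\leq G(z,w)\leq C\log(4/[z,w])$;
\item[(iii)] if $\mu=\overline Qe^{-\vphi}$ has unit length and
$\eps=\min_{i\neq j}[z_i,z_j]$, then
\begin{equation*}
\iint G(z,w)\,|\mu(w)|^2\,dA(w)\leq C\log(4/\eps).
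\end{equation*}
\end{itemize}
\end{lemma}
\begin{proof}
We have
$\prod_{i\in I}[z,z_i]^{-2\alpha_i}\leq\sum_{i\in I}[z,z_i]^{-2\alpha(I)}$.
Since all clusters have $\alpha(I)<1$, the functions $\Pi$ are bounded in
$L^p(d\Omega)$ for some $p>1$, uniformly on $\mathcal K$. They are also bounded
below by a positive constant.

Let $\Pi_0$ be the mean value of $\Pi$, and let $\psi$ be the solution of
$\Delta\psi=\delta(\Pi/\Pi_0-1)$ with mean value zero. It is uniformly bounded,
and
\begin{equation*}
\Delta(u-\psi)=\Pi\left(2e^{\psi}e^{u-\psi}-\delta/\Pi_0\right).
\end{equation*}
The maximum principle gives
$|u-\psi-\log(\delta/2\Pi_0)|\leq\sup|\psi|$, which proves (i).

Hence $W\geq c>0$, and $G$ is at most twice the Green function of $-\Delta+2c$.
This is the upper bound in (ii). For bounded $f\geq0$, the solution $h$ of
\eqref{Green} is a non-negative supersolution for an operator whose potential is
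bounded in $L^p$. In dimension $2$ the weak Harnack inequality \cite{Tru} holds
with every finite exponent. Integrating \eqref{Green}, we get
\begin{equation*}
\iint f\,dA=\iint hW\,d\Omega\leq\|W\|_{p}\,\|h\|_{p/(p-1)}\leq C\inf h.
\end{equation*}
This is the lower bound in (ii).

For (iii), write $|\mu|^2dA=\nu\,d\Omega$. By (i), the probability density $\nu$
is comparable to
\begin{equation}\label{density}
\frac{|P(z)|^2}{(1+|z|^2)^{n-4}}\prod_{i=1}^n[z,z_i]^{2\alpha_i-2}.
\end{equation}
The product is bounded below, so the coefficients of $P$ are bounded. Any point
$z$ is within $\eps/2$ of at most one $z_i$, whence
$\nu\leq C\eps^{-2n}\sum_i[z,z_i]^{2\alpha_i-2}$. Thus
$\|\nu\|_r\leq C\eps^{-2n}$ for some $r>1$. For small $s>0$, the inequalities of
Jensen and H\"older give
\begin{equation*}
\iint\log\frac4{[z,w]}\,\nu(w)\,d\Omega(w)\leq
\frac1s\log\iint\frac{4^s\,\nu(w)}{[z,w]^s}\,d\Omega(w)\leq
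\frac1s\log\left(C\eps^{-2n}\right).\qedhere
\end{equation*}
\end{proof}

\section{Curvature of the K\"ahler metrics on $\M_{0,n}$}
For a K\"ahler metric in holomorphic coordinates and a Hermitian matrix $H$, put
\begin{equation}\label{K}
K_{i\bar jk\bar l}=\del_k\del_{\bar l}\,g_{i\bar j}
-g^{a\bar b}\,\del_kg_{i\bar b}\,\del_{\bar l}\,g_{a\bar j},\qquad
K(H)=K_{i\bar jk\bar l}H^{i\bar j}H^{k\bar l}.
\end{equation}
The curvature is \emph{very strongly negative} in the sense of Siu \cite{Siu} if
$K(H)>0$ for all $H\neq0$. This implies negative sectional curvature. Indeed, the
curvature of the plane spanned by the real parts of $\xi$ and $\eta$ is a
negative multiple of $K(H)$, where
$H=\sqrt{-1}\,(\xi\otimes\bar\eta-\eta\otimes\bar\xi)\neq0$.

Let $\mu_1,\dots,\mu_d$ be the Beltrami differentials representing the coordinate
vectors on $\M_{0,n}$. In the next lemma $\alpha$ need not be admissible.

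\begin{lemma}\label{TW}
If $0<\alpha_i<1$ and $\delta>0$, then
\begin{equation}\label{curv}
K_{i\bar jk\bar l}=\int_{\widehat\CC\times\widehat\CC}G(z,w)
\Big((\mu_i\bar\mu_j)(z)(\mu_k\bar\mu_l)(w)+(\mu_i\bar\mu_l)(z)(\mu_k\bar\mu_j)(w)\Big)
dA(z)\,dA(w).
\end{equation}
\end{lemma}
\begin{proof}
When all $\alpha_i>\frac12$, this is the theorem of Schumacher and Trapani
\cite{ST}. The set of orders under consideration is convex. It therefore suffices
to show that, at a fixed point $t_0\in\M_{0,n}$, both sides are real-analytic in
$\alpha$.

For $t$ near $t_0$, identify the pointed spheres by a smooth family of
diffeomorphisms that are translations near the marked points. Near $z_i$ the
function $\Pi$ is then $|z-z_i(t_0)|^{-2\alpha_i}$ times a smooth positive
function. For $p>1$ close to $1$, equation \eqref{Leq} is given by a map
$W^{2,p}\to L^p$ which is holomorphic in $(u,\alpha)$, for complex $\alpha$ near
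the given one, and smooth in $t$. Its linearization $\Delta-2W$ is invertible.
By the implicit function theorem, $u\in W^{2,p}\subset C^0$ is holomorphic in
$\alpha$ and smooth in $t$.

Let $Q_1,\dots,Q_d$ correspond to the coordinate covectors. Near $z_i$, the
density $Q_a\overline Q_be^{-\vphi}$ is $e^{-u}|z-z_i(t_0)|^{2\alpha_i-2}$ times a
smooth function. As an element of $L^p$, it is again holomorphic in $\alpha$ and
smooth in $t$. By \eqref{norm}, the metric and its derivatives in $t$ are
analytic in $\alpha$, and so is the left side of \eqref{curv}. The right side is
a polynomial in the $g_{i\bar j}$ and in the pairings of these densities through
the operator $(2W-\Delta)^{-1}\colon L^p\to C^0$. It is analytic as well.
\end{proof}

The positivity argument in the next proof is the classical one for the
Weil--Petersson metric (cf.~\cite{Wol,Sch}). Condition (a) makes it uniform.

\begin{lemma}\label{bounds}
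Let $\alpha$ be admissible. There is $c>0$ such that
\begin{equation}\label{neg}
K(H)\geq c\,|H|_g^2
\end{equation}
on all of $\M_{0,n}$. Moreover, $|K|_g\leq C\log(4/\eps)$ for configurations of
distinct points in a compact subset of $U\cap\CC^n$.
\end{lemma}
\begin{proof}
Put $H(z,w)=H^{i\bar j}\mu_i(z)\overline{\mu_j(w)}$. Then
$H(w,z)=\overline{H(z,w)}$, and \eqref{curv} reads
\begin{equation*}
K(H)=\int_{\widehat\CC\times\widehat\CC}G(z,w)
\Big(H(z,z)H(w,w)+|H(z,w)|^2\Big)dA(z)\,dA(w).
\end{equation*}
The first term is non-negative because $G$ is positive definite. The second is at
least $(\inf G)\,|H|_g^2$. Since $Y_\alpha$ is the image of a compact subset of
$U\cap\CC^n$, part (ii) of Lemma \ref{est} gives \eqref{neg}. The upper bound
follows from \eqref{curv} in an orthonormal basis, the inequality
$2|\mu_i\bar\mu_j|\leq|\mu_i|^2+|\mu_j|^2$, and part (iii) of Lemma \ref{est}.
\end{proof}

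\section{Colliding singularities and negatively curved orbifolds}
From now on $\alpha$ is admissible. Let $B\subset\CC^d$ be a chart of $X_\alpha$,
and let $Z\subset B$ be the hypersurface on which some points collide. Let
$Z'\subset Z$ be the subset on which more than one pair collides; it has
codimension at least $2$. We regard $g$ as a K\"ahler metric on $B\setminus Z$,
with K\"ahler form $\omega$.

\begin{lemma}\label{pair}
Near every point of $Z\setminus Z'$ the metric $g$ is comparable to the Euclidean
metric of $B$.
\end{lemma}
\begin{proof}
Let $z_1$ and $z_2$ be the colliding points, and keep $z_{n-2},z_{n-1},z_n$
fixed. Put $s=z_1-z_2$ and $\theta=\theta_{12}$. By (b), the functions
$v=s^\theta,z_2,\dots,z_{n-3}$ are local coordinates on $B$.

Let $|P|$ be any norm on the polynomials in \eqref{Q}. We claim that
\begin{equation}\label{comp}
\|Q\|\asymp|P(z_1)|\,|s|^{-\theta}+|P|.
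\end{equation}
The integrand of $\|Q\|^2$ is comparable to \eqref{density}, so $\|Q\|\geq c|P|$.
If $P=1$, the substitution $z=z_2+s\zeta$ gives $\|Q\|^2\asymp|s|^{-2\theta}$,
because $|\zeta-1|^{2\alpha_1-2}|\zeta|^{2\alpha_2-2}$ is integrable over $\CC$.
If $P(z_1)=0$, the integrand near the collision is at most
$C|P|^2|z-z_2|^{2\alpha_2-2}$, so $\|Q\|\leq C|P|$. Now \eqref{comp} follows from
the triangle inequality.

Up to the factor $-\pi$, the covector corresponding to $Q$ is
\begin{equation*}
\theta^{-1}s^{1-\theta}(\res_{z_1}Q)\,dv+(\res_{z_1}Q+\res_{z_2}Q)\,dz_2
+\sum_{i=3}^{n-3}(\res_{z_i}Q)\,dz_i.
\end{equation*}
The first coefficient has modulus comparable to $|P(z_1)|\,|s|^{-\theta}$. The
others are linear forms in $P$ that are continuous up to $s=0$. Together with
$P(z_1)$ they remain linearly independent at $s=0$. Indeed, if they all vanish,
then $Q$ has at most three simple poles, so $Q=0$. Hence the Euclidean norm of
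the covector is also comparable to the right side of \eqref{comp}.
\end{proof}

\begin{lemma}\label{reg}
The metric $g$ extends to a positive definite K\"ahler metric on $B$ with local
potentials $\Psi$ of class $C^3$. The distributional derivatives
$\Psi_{i\bar jk\bar l}$ are locally integrable functions.
\end{lemma}
\begin{proof}
We shrink $B$ when necessary. By Lemma \ref{bounds} the bisectional curvature is
negative. So, for every constant vector $\xi\neq0$, the function $\log|\xi|_g^2$
is plurisubharmonic on $B\setminus Z$. By Lemma \ref{pair} it extends across
$Z\setminus Z'$. It then extends across $Z'$, as every plurisubharmonic function
does across an analytic set of codimension $2$. In particular it is locally
bounded above. Thus the coefficients $g_{i\bar j}$ are bounded.

The function $f=\log\det(g_{i\bar j})$ is likewise plurisubharmonic on $B$. The
current $\ddb f$ has no mass on $Z\setminus Z'$, where $f$ is locally bounded by
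Lemma \ref{pair}. It has no mass on $Z'$, because closed positive
$(1,1)$-currents do not charge analytic sets of codimension $2$. Outside $Z$ it
is minus the Ricci form, whose coefficients are $O(\log(4/\eps))$ by
Lemma \ref{bounds} and the boundedness of $g_{i\bar j}$.

The product $\prod_{i\neq j}(z_i-z_j)$ is a non-zero holomorphic function on $B$
of modulus at most $C\eps$. Hence $\log(4/\eps)\in L^p$ for all finite $p$. It
follows that the Euclidean Laplacian of $f$ is in $L^p$, so $f\in C^{1,\gamma}$
for $0<\gamma<1$. In particular $\det(g_{i\bar j})$ is bounded below, and $g$ is
comparable to the Euclidean metric on all of $B$.

The form $\omega$ is bounded, and it is closed outside a set of real codimension
$2$. It is therefore closed as a current. So $\omega=\ddb\Psi$, where $\Psi$ is a
continuous plurisubharmonic function with bounded Laplacian, and
\begin{equation*}
\det(\Psi_{i\bar j})=e^f.
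\end{equation*}
By a theorem of Wang \cite{Wan}, a continuous plurisubharmonic weak solution with
bounded Laplacian and positive H\"older right side has H\"older continuous second
derivatives. Since $e^f\in C^{1,\gamma}$, the Schauder estimates for difference
quotients then give $\Psi\in C^3$.

Outside $Z$, formula \eqref{K} shows that $\Psi_{i\bar jk\bar l}$ is
$K_{i\bar jk\bar l}$ plus a bounded function, so it is integrable. The functions
$\Psi_{i\bar jk}$ are bounded and $Z$ has real codimension $2$. Hence their
distributional derivatives acquire no term supported on $Z$.
\end{proof}

We do not claim that $g$ itself is smooth on $X_\alpha$. Lemma \ref{reg} is
enough, because the curvature is linear in the fourth derivatives of the
potential.

\begin{theorem}\label{T1}
For every admissible set of orders $\alpha$, the compact orbifold $X_\alpha$
carries a smooth K\"ahler metric of very strongly negative curvature. In
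particular, its sectional curvature is negative.
\end{theorem}
\begin{proof}
Cover $X_\alpha$ by finitely many charts on which the local groups act unitarily
and $\omega$ has invariant potentials $\Psi_a$. Let $\chi_a$ be a subordinate
partition of unity, and let $\eta_r$ be a non-negative radial mollifier of radius
$r$. Put
\begin{equation*}
e_a=\Psi_a*\eta_r-\Psi_a,\qquad \omega_r=\omega+\ddb\sum_a\chi_ae_a.
\end{equation*}
In the chart $b$, the form $\omega_r$ has the potential
\begin{equation*}
\sum_a\chi_a(\Psi_b-\Psi_a)+\sum_a\chi_a\cdot(\Psi_a*\eta_r).
\end{equation*}
This is smooth, since the differences $\Psi_b-\Psi_a$ are pluriharmonic. By
Lemma \ref{reg}, $e_a\to0$ in $C^3$ near the support of $\chi_a$ as $r\to0$. So
$\omega_r$ is a K\"ahler form for small $r$.

In any holomorphic coordinates, $K_{i\bar jk\bar l}$ equals
$\Psi_{i\bar jk\bar l}$ plus a continuous function of the derivatives of orders
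$2$ and $3$. Write $K[\,\cdot\,]$ for the tensor of a given form. Then, almost
everywhere and with uniform error terms,
\begin{align*}
K[\omega_r]&=K[\omega]+\sum_a\chi_a\,(e_a)_{i\bar jk\bar l}+o(1)\\
&=\sum_a\chi_a\,K[\omega+\ddb e_a]+o(1).
\end{align*}
In the coordinates of the chart $a$, the last assertion of Lemma \ref{reg} gives
\begin{equation*}
K[\omega+\ddb e_a]=K[\omega]*\eta_r+o(1).
\end{equation*}
Evaluate this on a constant matrix $H$. By \eqref{neg} and the continuity of $g$,
the result is at least $(c-o(1))|H|_g^2$. Therefore $K[\omega_r](H)>0$ for all
$H\neq0$ once $r$ is small.
\end{proof}

A compact Riemannian orbifold of non-positive curvature is developable
\cite[III.$\mathcal G$.2]{BH}. This gives the following.

\begin{corollary}\label{C1}
The universal cover $\widetilde X_\alpha$ is a complete K\"ahler manifold of
pinched negative curvature, on which $\Gamma_\alpha$ acts faithfully, properly
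and cocompactly. The group $\Gamma_\alpha$ is Gromov hyperbolic, and its boundary
is the sphere $S^{2n-7}$.
\end{corollary}

\begin{remark}
For $\alpha^B$ this says that the mapping class group of the sphere with seven
punctures, modulo fifth powers of half twists, is hyperbolic with boundary $S^7$.
For $n=5$ and $\alpha_i=\frac12-\frac1{2m}$, $m\geq6$, with five different
colors, $X_\alpha$ is covered by Hirzebruch's surface of exponent $m$ for the
complete quadrilateral (cf.~\cite{Zh2}).
\end{remark}

\section{A smooth fourfold and its Chern numbers}
\begin{theorem}\label{T2}
For $\alpha=\alpha^A$ the group $\Gamma_\alpha$ has a torsion-free subgroup of
finite index. Thus $X_\alpha$ is finitely covered by a compact K\"ahler fourfold
$M$ of very strongly negative curvature.
\end{theorem}
\begin{proof}
Put the two points of order $\frac{19}{30}$ at $0$ and $\infty$. Let $\Br_k$ be
the braid group of $k$ points in $\CC^*$. It is generated by half twists
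$\sigma_1,\dots,\sigma_{k-1}$ and by the braid $\tau_1$ that takes the innermost
point around $0$. The elements $\tau_1$ and $\tau_{i+1}=\sigma_i\tau_i\sigma_i$
commute, and
\begin{equation*}
\Gamma_\alpha=\Br_5\big/\big\langle\!\big\langle\,
\tau_1\cdots\tau_5,\ \sigma_1^3,\ \tau_1^5,\ \tau_5^5\,\big\rangle\!\big\rangle.
\end{equation*}

Let $q=e^{\pi\sqrt{-1}/3}$ and $\zeta=e^{2\pi\sqrt{-1}/5}$. The relations
$(\sigma_i-1)(\sigma_i+q^{-1})=0$ imply $\sigma_i^3=1$, and they define the affine
Hecke algebra as a quotient of the group algebra of $\Br_k$. We use modules in
Young's seminormal form \cite{AK,Ram}. They have a basis of common eigenvectors of
the elements $L_i=q^{i-1}\tau_i$, labelled by their weights
$(\ell_1,\dots,\ell_k)$. The operator $\sigma_i$ mixes a weight only with the one
obtained by exchanging $\ell_i$ and $\ell_{i+1}$. The only denominators in the
formulas are $\ell_i-\ell_{i+1}$, so the following modules are defined for our
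value of $q$.
\begin{itemize}
\item For a set $S$ of $k$ fifth roots of unity, $E(S)$ is the principal series
module, whose weights are the orderings of $S$. No ratio of elements of $S$
equals $q$, so $E(S)$ is the regular module over the finite Hecke algebra
generated by the $\sigma_i$. For $k=5$ we denote it by $E$.
\item $E'$ is the $10$-dimensional module attached to the pair of diagrams
$((2,2),(1))$. Its weights are obtained by inserting $\zeta$ anywhere in
$(1,q,q^{-1},1)$ or in $(1,q^{-1},q,1)$.
\end{itemize}
On both $E$ and $E'$ we have $L_1^5=L_5^5=1$, and $L_1\cdots L_5$ is a scalar. We
obtain a homomorphism $\Gamma_\alpha\to\PGL(E)\times\PGL(E')$. By Selberg's lemma
it suffices to show that its kernel is torsion-free.

Let $\gamma$ be an element of finite order in the kernel. By
Corollary \ref{C1} it fixes a point of $\widetilde X_\alpha$. In the
corresponding configuration, $a\leq2$ of the five moving points are at $0$,
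$b\leq2$ are at $\infty$, and $k=5-a-b\geq1$ are in $\CC^*$. An element of the
local group is represented by a braid that first rotates a nearby configuration,
through an angle $\vartheta\in[0,2\pi)$ preserving the given one, and then
returns through nearby configurations. So, up to conjugacy,
\begin{equation*}
\gamma=(\gamma_0,\gamma_1,\gamma_\infty)\in\Br_a\times\Br_k\times\Br_b\subset\Br_5,
\end{equation*}
where the factors live in concentric annuli, and $\gamma_1$ is the rotation
followed by braids in small discs around the clusters. Up to scalar factors, the
restriction of $E$ to this product is
$\bigoplus E(S_0)\otimes E(S_1)\otimes E(S_\infty)$, summed over the partitions
of the fifth roots of unity into sets of sizes $a,k,b$. Hence each of
$\gamma_0,\gamma_1,\gamma_\infty$ acts by a scalar on every $E(S)$ of the
appropriate size.

Suppose that $\vartheta\neq0$. Join $0$ to a point of an innermost cluster in
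$\CC^*$ by an arc that is radial outside the small disc. Its image under
$\gamma_1$ is an arc to another cluster, and the two arcs meet only at $0$. The
twists in $\Br_k$ about these arcs are conjugate by $\gamma_1$, so they agree on
$E(S_1)$. But this pair of twists is conjugate, in some order, to the pair
$\tau_1$, $\sigma_1\tau_1\sigma_1^{-1}$. Then $\sigma_1$ commutes with $L_1$, and
$L_2L_1^{-1}=q\sigma_1^2$ has order dividing $6$. This is impossible, since its
eigenvalues have order $5$.

Thus $\vartheta=0$, and $\gamma_1$ is conjugate to a word in
$\sigma_1,\dots,\sigma_{k-1}$. The image of this word in the finite Hecke algebra
is a scalar, and the trivial representation shows that the scalar is $1$. So the
word is trivial in the reflection representation. For $k\leq5$ that
representation is faithful on the braid group modulo $\sigma_1^3$ \cite{Cox}.
Hence $\gamma_1=1$ in $\Gamma_\alpha$.

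If $a=2$, then $E(\{1,\zeta\})$ is the reflection representation of
$G_{18}=\Br_2/\langle\!\langle\tau_1^5,\sigma_1^3\rangle\!\rangle$. The center of
this group is generated by $\tau_1\tau_2$ and has order $30$. The same holds at
$\infty$, with $\tau_5^{-1},\sigma_4$ in place of $\tau_1,\sigma_1$. So in all
cases
\begin{equation*}
\gamma=(\tau_1\cdots\tau_a)^i(\tau_{6-b}\cdots\tau_5)^j,
\end{equation*}
where we take $i=0$ if $a=0$ and $j=0$ if $b=0$. In a weight of $E$, exchange the
first or the last entry with one of the $k$ middle entries. Since $\gamma$ is a
scalar, $i$ and $j$ are divisible by $5$. A factor with $a=1$ or $b=1$ is then
trivial, so we may write $\gamma=(\tau_1\tau_2)^i(\tau_4\tau_5)^j$ with $i,j$
divisible by $5$.

Finally, consider the weights
\begin{equation*}
(\zeta,1,q,q^{-1},1),\qquad(1,q,\zeta,q^{-1},1),\qquad(1,q,q^{-1},1,\zeta)
\end{equation*}
of $E'$. Up to a common factor, the eigenvalues of $\gamma$ on them are $q^{-j}$,
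$q^{i-j}$ and $q^i$. These coincide only if $q^i=q^j=1$. Hence $i$ and $j$ are
divisible by $30$, and $\gamma=1$.
\end{proof}

To distinguish $M$ from the earlier examples we use the class
\begin{equation*}
\Theta=2(d+1)c_2-d\,c_1^2=c_1^2-2N\ch_2,\qquad N=d+1=n-2,
\end{equation*}
which vanishes for ball quotients. We regard the orbifold Chern classes of
$X_\alpha$ as $\Sigma$-invariant elements of $H^*(Y_\alpha,\QQ)$.

Let $x_i$ be the first Chern class of the line bundle $T_i=T_{z_i}\widehat\CC$ on
$Y_\alpha$. For each $i$, the adjoint bundle of $U\to Y_\alpha$ has a filtration
with quotients $T_i$, $\mathcal O$, $T_i^{-1}$. So $\beta=x_i^2$ does not depend
on $i$. The tangent bundle is the quotient of $\bigoplus T_i$ by the adjoint
bundle, whence
\begin{equation*}
c_1(Y_\alpha)=\sum_ix_i,\qquad \ch_2(Y_\alpha)=\tfrac12N\beta.
\end{equation*}
Since $(z_i-z_j)^2$ is a section of $T_i\otimes T_j$, the divisor $z_i=z_j$ has
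the class $D_{ij}=\frac12(x_i+x_j)$.

\begin{lemma}\label{chern}
For every admissible $\alpha$,
\begin{equation*}
\Theta(X_\alpha)=\frac{\delta^2}4\Big((x_1+\dots+x_n)^2-N^2\beta\Big)
=\frac{\delta^2}4\,\Theta(Y_\alpha).
\end{equation*}
\end{lemma}
\begin{proof}
Pull back to a finite normal cover of $Y_\alpha$ that maps to the orbifold
$X_\alpha$, and on which the divisors $\theta_{ij}D_{ij}$ are Cartier. In the
coordinates $v=s^{\theta}$ of Lemma \ref{pair} one sees that the complex
\begin{equation*}
0\to TX_\alpha\to TY_\alpha\to
\bigoplus_{i<j}\mathcal O(D_{ij})/\mathcal O(\theta_{ij}D_{ij})\to0
\end{equation*}
is exact outside the triple collisions $z_i=z_j=z_k$. These have codimension $2$
and classes $D_{ij}D_{ik}$. Therefore
\begin{align*}
c_1(X_\alpha)&=\sum_ix_i+\sum_{i<j}(\theta_{ij}-1)D_{ij},\\
\ch_2(X_\alpha)&=\frac N2\beta+\frac12\sum_{i<j}(\theta_{ij}^2-1)D_{ij}^2
+\sum_{i<j<k}\kappa_{ijk}D_{ij}D_{ik}.
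\end{align*}
Up to sign and the degree of the cover, $\kappa_{ijk}$ is the alternating sum of
the generic lengths of the homology along the triple collision. So it can be
computed in the transversal plane $V_{\{i,j,k\}}$, equivariantly under
dilations. There the tangent space has weights $1,1$, and each divisor has weight
$1$. By Lemma \ref{local}, both weights of the orbifold tangent space are
$1-\alpha_i-\alpha_j-\alpha_k$. Thus
\begin{equation*}
(1-\alpha_i-\alpha_j-\alpha_k)^2=
1+\tfrac12(\theta_{ij}^2+\theta_{ik}^2+\theta_{jk}^2-3)+\kappa_{ijk},
\end{equation*}
that is, $\kappa_{ijk}=\alpha_i\alpha_j+\alpha_i\alpha_k+\alpha_j\alpha_k$.
Collisions that do not occur have zero class, so the sums may be taken over all
pairs and triples.

Now substitute $D_{ij}^2=\frac12(\beta+x_ix_j)$ and
$D_{ij}D_{ik}=\frac14(\beta+x_ix_j+x_ix_k+x_jx_k)$. We get
\begin{align*}
c_1(X_\alpha)&=-\frac12\sum_i(\delta+N\alpha_i)\,x_i,\\
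\ch_2(X_\alpha)&=\frac14\sum_{i<j}\big(\delta(\alpha_i+\alpha_j)+N\alpha_i\alpha_j\big)x_ix_j
+\Big(\frac N8\Big(\delta^2+\sum_i\alpha_i^2\Big)+\frac{\delta(\delta+2)}4\Big)\beta.
\end{align*}
Hence
$c_1^2-2N\ch_2=\frac12\delta^2\sum_{i<j}x_ix_j+\frac14\delta^2(n-N^2)\beta$,
which is the stated formula.
\end{proof}

\begin{theorem}\label{T3}
The fourfold $M$ of Theorem \ref{T2} satisfies $\int_M(5c_2-2c_1^2)^2>0$. No
finite unramified cover of $M$ is homotopy equivalent to a compact ball quotient,
or to a finite cover of one branched along a smooth totally geodesic divisor.
\end{theorem}
\begin{proof}
For a homogeneous polynomial $F$ of degree $d$, the volume formula for polygon
spaces (see \cite{Man}) gives, after polarization,
\begin{equation*}
\int_{Y_\alpha}F(x_1,\dots,x_n)=-\frac12\sum_{\alpha(I)<1}(-1)^{|I|}F(\epsilon^I).
\end{equation*}
Here $\epsilon^I_i=-1$ for $i\in I$, and $\epsilon^I_i=1$ otherwise. For
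$\alpha^A$, the numbers of sets $I$ with $\alpha(I)<1$ and $|I|=0,\dots,5$ are
$1,7,20,30,5,1$. The corresponding values of $(\sum x_i)^2-25x_1^2$ are
$24,0,-16,-24,-24,-16$. Therefore
\begin{equation*}
\int_{Y_\alpha}\Theta(Y_\alpha)^2=
-\tfrac12\big((1-30+5)\cdot576+(20-1)\cdot256\big)=4480.
\end{equation*}
In dimension $4$ we have $\Theta=2(5c_2-2c_1^2)$. By Lemma \ref{chern},
$\int\Theta^2>0$ on $M$ and on all its finite covers.

Now let $M'$ be a cover of a four-dimensional ball quotient, branched along a
smooth totally geodesic divisor, which may be empty. Let $R_k$ be the components
of the ramification divisor, and $m_k$ their ramification indices. The $R_k$ are
disjoint. Write the pull-back of the canonical class of the ball quotient as
$5h$. Then
\begin{equation*}
\ch(TM')=5e^{-h}-1+\sum_k\left(e^{R_k}-e^{m_kR_k}\right).
\end{equation*}
The branch divisor is totally geodesic, so $m_kR_k=-h$ on $R_k$. This gives
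\begin{equation*}
\Theta(M')=-4\sum_k(m_k-1)^2R_k^2,\qquad
\int_{M'}\Theta^2=-16\sum_k\frac{(m_k-1)^4}{m_k^3}\int_{R_k}h^3\leq0.
\end{equation*}
By Siu's theorem \cite{Siu}, a compact K\"ahler manifold homotopy equivalent to
one of very strongly negative curvature and dimension at least $2$ is
biholomorphic or conjugate biholomorphic to it. In dimension $4$ the two have the
same Chern numbers. Since $M'$ is projective, it is not homotopy equivalent to a
finite cover of $M$.
\end{proof}

\section{Reflection groups and maps to the ball}
The generators of $\Gamma_\alpha$ described in Section 2 act on
$\widetilde X_\alpha$ as complex reflections: each has finite order and fixes a
hypersurface pointwise. The reflection groups of \cite{MS,Der} come with an
equivariant branched map to the ball. For our examples there is a parity
obstruction to such a map.

\begin{theorem}\label{T4}
Let $\alpha$ be $\alpha^A$, $\alpha^B$, or $\alpha^{(p)}$ with odd $p\geq9$. Then
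no holomorphic map $f\colon\widetilde X_\alpha\to\BB^d$ with discrete fibers is
equivariant with respect to a homomorphism $\rho\colon\Gamma_\alpha\to\PU(d,1)$.
\end{theorem}
\begin{proof}
Suppose that $f$ and $\rho$ exist. Let $\sigma_1,\dots,\sigma_4$ be the standard
half twists of the points $1,\dots,5$; they have odd order. Let
$\Delta_4=(\sigma_1\sigma_2\sigma_3)^4$ and $\Delta_5=(\sigma_1\cdots\sigma_4)^5$
be the twists about the first four and the first five points. There are Dehn
twists $a_j$ about the pairs $\{5,j\}$, $6\leq j\leq n$, which commute with
$\sigma_1,\sigma_2,\sigma_3$ and satisfy
\begin{equation}\label{lantern}
\Delta_4=a_6\cdots a_n\,\Delta_5.
\end{equation}
For $n=7$ this is the lantern relation. For $n=6$ it holds because $\Delta_5=1$
and $\Delta_4=a_6$.

Since $f$ has discrete fibers, each $\rho(\sigma_i)$ and $\rho(a_j)$ fixes a
hypersurface of $\BB^d$. It therefore has a unique lift to $\GL(n-2,\CC)$ that
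fixes a hyperplane pointwise. We denote the lifts by the same letters. By
uniqueness, they satisfy the braid and commutation relations, and their orders
divide the original ones.

Suppose first that two of the matrices $\sigma_1,\dots,\sigma_4$ coincide. Then
the braid relations force all four to coincide. The group $\Gamma_\alpha$ is
generated by a chain of half twists, together with $a_6$ in the case of
$\alpha^A$. So $\rho(\Gamma_\alpha)$ is abelian and generated by finitely many
elements of finite order, hence finite. Then $f$ is invariant under a cocompact
group and is constant, a contradiction.

So the $\sigma_i=1+v_i\otimes\lambda_i$ are distinct reflections. Denote their
common non-trivial eigenvalue by $-t$. It has odd order, so $t^4\neq1$ and
$t^5\neq1$. The relations give
\begin{equation*}
\lambda_i(v_j)=0\quad\text{for }|i-j|>1,\qquad
\lambda_i(v_{i+1})\,\lambda_{i+1}(v_i)=t.
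\end{equation*}
For $k=4,5$ the determinant of $(\lambda_i(v_j))_{i,j<k}$ is
$\pm(1+t+\dots+t^{k-1})\neq0$. Hence $\CC^{n-2}=V_k\oplus F_k$, where $V_k$ is
spanned by $v_1,\dots,v_{k-1}$ and $F_k$ is fixed by
$\sigma_1,\dots,\sigma_{k-1}$. The space $V_k$ is the irreducible reduced Burau
representation, on which $\Delta_k$ acts as $t^k$.

The matrices $\Delta_5$ and $a_j$ commute with $\sigma_1,\sigma_2,\sigma_3$. So
they preserve $F_4$ and act by scalars on $V_4$. As $\dim V_4=3$, each $a_j$ is
the identity there. Relation \eqref{lantern} holds up to a scalar factor, and its
restriction to $V_4$ shows that
\begin{equation*}
\Delta_4=t^{-1}a_6\cdots a_n\,\Delta_5.
\end{equation*}
On the space $F_4$, of dimension $n-5$, we have $\Delta_4=1$ and
$\det\Delta_5=t^5$. Taking determinants there, we obtain
\begin{equation*}
\det a_6\cdots\det a_n=t^{\,n-10}.
\end{equation*}
For $\alpha^A$ and $\alpha^B$ the left side is a fifth root of unity, whereas
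$t^{-3}$ has even order. For $\alpha^{(p)}$ the left side is $\pm1$, whereas
$t^{-4}$ has odd order greater than $1$. Both cases are impossible.
\end{proof}

\begin{corollary}
There are two compact K\"ahler orbifolds of dimension $4$, and infinitely many of
dimension $3$, which have negative sectional curvature and whose universal covers
admit no equivariant holomorphic map with discrete fibers to the ball of the same
dimension.
\end{corollary}
\begin{proof}
Apply Theorems \ref{T1} and \ref{T4}. The orbifolds are distinguished by the
orders of their reflections.
\end{proof}

\end{document}
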